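\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\width}{width}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\parindent 0in
\parskip 1em
\title{On the Macroscopic Dimension of Mean Convex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{s1}

A positive lower bound on the mean curvature of the boundary forces a Euclidean domain to be thin. The solid cylinder $B^k(r)\times\R^{n-k}$ indicates how thin: its boundary has mean curvature $(k-1)/r$, and a ball of radius $r$ can slide inside it in $n-k$ independent directions. One expects that, once the mean curvature exceeds this value, a ball of radius $r$ can travel far in at most $n-k-1$ directions, however complicated the domain may be.

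In this paper we prove that this is so. By a \emph{domain} we mean a closed subset $X\subset\R^n$ which is a smooth $n$-manifold with nonempty boundary. It need not be bounded or connected. Let $H$ be the sum of the principal curvatures of $\partial X$, so that $H=n-1$ for the unit ball, and put
\[
d(x)=\dist(x,\partial X),\qquad X_{-r}=\{x\in X\mid d(x)>r\}.
\]
All distances are Euclidean. For $Y\subset\R^n$, the Urysohn width $\width_q(Y)$ is the infimum of the numbers $D$ for which some continuous map from $Y$ to a polyhedron of dimension at most $q$ has all fibers of diameter at most $D$. If this number is finite, $Y$ is said to have macroscopic dimension at most $q$.

Gromov made the following three conjectures, which we paraphrase in our notation.

A) If $H\ge k-1+\epsilon$ with $\epsilon>0$, then $\width_{n-k-1}(X_{-1})$ is bounded in terms of $n$ and $\epsilon$ (see \cite[Conjecture 10]{g19} and \cite[1.D]{g22}).

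B) If $H\ge1$, there is a continuous map $X\to X$ whose image has dimension at most $n-2$ and which moves points by at most a constant depending on $n$ (see \cite{g19} and \cite{wz}).

C) If $H\ge n-2$, then the connected components of $X_{-1}$ are bounded (see the remark following \cite[1.D]{g22}).

The closest earlier result is Gromov's Narrow Tunnel Theorem \cite[1.D]{g22}. It says that if $n\le8$ and $H\ge n-2$, then the components of $X_{-(1+\epsilon)}$ have diameters bounded in terms of $n$ and $\epsilon$. This is the case $k=n-1$ of A) in low dimensions. The proof combines $\mu$-bubbles with the Dirac operator, and Gromov remarks that he sees no elementary one. In connection with B), Wang and Zhu \cite{wz} bounded $\width_1$ of mean convex three-manifolds of nonnegative Ricci curvature by using mean curvature flow. More recently, restrictions on the dimension have been removed from many $\mu$-bubble arguments (see for instance \cite{bz}), and the codimension two Urysohn width has been bounded under positive scalar curvature in all dimensions \cite{o1,o2}. A bound for $\width_{n-2}(X)$ can be approached through the latter results by doubling $X$, and we claim no novelty for such a bound; B) asks in addition that the map take its values in $X$. We know of no earlier proof of A) for $2\le k\le n-2$, of B) in general dimension, or of C).

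Our argument bears some resemblance to the treatment of tubes of arbitrary codimension by Lin and Lu \cite{ll}, which builds on \cite{dek}. They compare the bottom of the Dirichlet spectrum of a tube having $k$-dimensional fibers with that of the straight cylinder, using a trial function made of two factors. One factor is radial in the fibers. It is chosen so that the $k$ fiber directions contribute exactly the threshold of the cylinder, and it does not notice how the fibers turn. The other lives on the base and varies so slowly that it costs almost nothing. A similar splitting appears here, with $(k-1)/r$ in place of their spectral threshold. Our trial function is $(d-r)e^{g}$. The radial factor $d-r$ accounts exactly for $k$ directions, while $g$ is built from wide bump functions. Instead of a Rayleigh quotient, we estimate the indices of critical points. Two difficulties have to be met.

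First, a general domain comes with no base manifold, and so with no preferred horizontal directions. We therefore estimate the Hessian on all $(n-k)$-planes at once. Recall that a hypersurface is $p$-convex if any $p$ of its principal curvatures have nonnegative sum. Such hypersurfaces and the corresponding functions were studied by Sha \cite{sha}, Wu \cite{wu}, and Harvey and Lawson \cite{hl}; for the mean convex case see Lawson and Michelsohn \cite{lm}. It is classical that $p$-convexity is preserved when a boundary is moved inward \cite{g91}. We will see that it also improves: if $H\ge h$, then mean convexity has turned into $(n-k)$-convexity at depth $(k-1)/h$.

Second, $p$-convexity bounds the homotopy dimension but not the width. A round tube about $\R^p$ is contractible and $p$-convex, yet its macroscopic dimension is $p$. To bound the width we must control how far the Morse theoretic deformations move points. The slowly varying factor does this. We switch on its bumps one color at a time, using a colored cover of the kind familiar from the theory of asymptotic dimension.

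Next we fix some terminology. For a symmetric $n\times n$ matrix $M$ and a linear subspace $E$, let $\tr_EM$ be the trace of the restriction of the quadratic form $M$ to $E$, and let
\[
\sigma_p(M)=\min_{\dim E=p}\tr_EM .
\]
This is the sum of the $p$ smallest eigenvalues. It is concave and nondecreasing in $M$, and $\sigma_p(M+M')\ge\sigma_p(M)-p\|M'\|$. If $\sigma_p(M)>0$, then $M$ has at most $p-1$ nonpositive eigenvalues. The symbol $C_n$ denotes constants that depend only on $n$.

\begin{definition}
Let $\phi$ and $\theta$ be continuous functions on an open subset of $\R^n$. We say that $\sigma_p(\Hess\phi)\ge\theta$ in the support sense if for each point $x$ there is a smooth function $\phi_x\le\phi$, defined near $x$, with $\phi_x(x)=\phi(x)$ and $\sigma_p(\Hess\phi_x(x))\ge\theta(x)$.
\end{definition}

\begin{definition}
Let $Y\subset\Omega\subset\R^n$. We say that $Y$ is $D$-deformable in $\Omega$ to dimension $q$ if there is a homotopy $R_t:Y\to\Omega$, $0\le t\le1$, such that $R_0$ is the inclusion, $|R_t(x)-x|\le D$ for all $x$ and $t$, and $R_1(Y)$ lies in a polyhedron of dimension at most $q$ contained in $\Omega$.
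\end{definition}

In this situation the fibers of $R_1$ have diameter at most $2D$, so $\width_q(Y)\le2D$. Our results are the following.

\begin{theorem}\label{thm1}
Let $X\subset\R^n$ be a domain with $H\ge h>0$. Let $1\le k\le n-1$ and $r=(k-1)/h$. Then on $X_{-r}$ the function $\phi=-\log(d-r)$ satisfies
\begin{equation}\label{main}
\sigma_{n-k}(\Hess\phi)\ge\frac hd
\end{equation}
in the support sense. Moreover, $X_{-r}$ has the homotopy type of a CW complex of dimension at most $n-k-1$.
\end{theorem}

\begin{theorem}\label{thm2}
Let $X\subset\R^n$ be a domain with $H\ge k-1$, where $2\le k\le n-1$, and let $0<\epsilon\le1$. Then $X_{-(1+\epsilon)}$ is $D$-deformable in $X_{-1}$ to dimension $n-k-1$, with
\[
D=C_n\sqrt{\log(2/\epsilon)} .
\]
\end{theorem}

\begin{theorem}\label{thm3}
Let $X\subset\R^n$, $n\ge2$, be a domain with $H\ge1$. Then $X$ is $C_n$-deformable in itself to dimension $n-2$.
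\end{theorem}

Theorem \ref{thm3} proves B); we make no attempt to find the best constant. The last two theorems together give A).

\begin{corollary}\label{cor1}
Let $1\le k\le n-1$ and $0<\epsilon\le1$, and let $X\subset\R^n$ be a domain with $H\ge k-1+\epsilon$. Then the set of centers of unit balls contained in $X$ satisfies
\[
\width_{n-k-1}\{d\ge1\}\le
\begin{cases}
C_n\sqrt{\log(2/\epsilon)}&\text{if }k\ge2,\\
C_n/\epsilon&\text{if }k=1.
\end{cases}
\]
\end{corollary}

The cylinder $B^k(1)\times\R^{n-k}$ shows that the threshold $k-1$ is optimal, since $\R^{n-k}$ has infinite $\width_{n-k-1}$ by Lebesgue's covering theorem. The cylinder $B^{k+1}(1)\times\R^{n-k-1}$ shows that the dimension $n-k-1$ cannot be lowered.

For $k=n-1$ we can reach the threshold itself, and we obtain C) with the best possible bound.

\begin{theorem}\label{thm4}
Let $X\subset\R^n$, $n\ge3$, be a domain with $H\ge n-2$. Then every connected component of $X_{-1}$ is convex and has diameter at most
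\[
\frac{\pi}{\sqrt{n-2}} .
\]
This constant is optimal for every $n$.
\end{theorem}

\section{Geometry of Inner Parallel Sets}\label{s2}

Fix an interior point $c$ of $X$ and a nearest point $y\in\partial X$. Let $\nu$ be the inner unit normal at $y$, so that $c=y+d(c)\nu$. For $v\in\R^n$ write $v^T=v-\langle v,\nu\rangle\nu$. Near $y$ the boundary is a graph
\[
\{y+w+\gamma(w)\nu\mid w\perp\nu\},\qquad\gamma(0)=0,\quad\nabla\gamma(0)=0 .
\]
Its second fundamental form at $y$ is $A=\Hess\gamma(0)$. We extend $A$ to $\R^n$ by letting it vanish on $\nu$. Thus $\tr A=H(y)$.

The function $d$ need not be smooth at $c$. We use only the following upper bound, which holds for all small $v\in\R^n$ and all small $w\perp\nu$, because its right side is the distance from $c+v$ to a boundary point:
\begin{equation}\label{upper}
d(c+v)\le\sqrt{\big(d(c)+\langle v,\nu\rangle-\gamma(w)\big)^2+|v^T-w|^2}.
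\end{equation}

\begin{lemma}\label{lem1}
With $d=d(c)$ we have
\begin{equation}\label{focal}
A\le\frac1d\,(I-\nu\otimes\nu).
\end{equation}
Furthermore, there is a smooth function $\ell$ near $c$, bounding the distance function from above, such that
\[
\ell(c)=d,\qquad\nabla\ell(c)=\nu,\qquad\Hess\ell(c)=-A .
\]
\end{lemma}

\textbf{Proof.}
With $v=0$, inequality \eqref{upper} reads $d^2\le(d-\gamma(w))^2+|w|^2$. The terms of second order give $d\,A(w,w)\le|w|^2$, which is \eqref{focal}. With $w=v^T$, the right side of \eqref{upper} is
\[
\ell(c+v)=d+\langle v,\nu\rangle-\gamma(v^T),
\]
and this function has the required properties.
\qed

Inequality \eqref{focal} is the familiar condition that the factor $I-tA$ in the Fermi coordinate metric does not degenerate for $0\le t<d$. Taking its trace gives the classical bound on the inradius.

\begin{corollary}\label{cor2}
If $H\ge h>0$, then $d\le(n-1)/h$ on $X$.
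\end{corollary}

The next lemma says that any $k$ directions, regarded as the fiber of a tube of radius $d$, can use up only a limited share of the mean curvature.

\begin{lemma}\label{lem2}
Let $E$ be an $(n-k)$-plane and let $s$ be the length of the orthogonal projection of $\nu$ to $E$. Then
\[
\tr_EA\ge H(y)-\frac{k-1+s^2}{d}.
\]
\end{lemma}

\textbf{Proof.}
The space $E^\perp$ has dimension $k$, and the projection of $\nu$ to it has squared length $1-s^2$. By \eqref{focal},
\[
\tr_{E^\perp}A\le\frac{k-(1-s^2)}d .
\]
Subtract this from $\tr A=H(y)$.
\qed

\section{Lower Bound Estimate of the Hessian}\label{s3}

We need to replace $\phi$ by a smooth function. The following approximation lemma is standard. The argument is Richberg's \cite{ri}; compare \cite[I.5.E]{dem}, \cite{wu} and \cite{hl}. We include it because we need the lower bound to be retained.

\begin{lemma}\label{lem3}
Let $\phi$ and $\theta>0$ be continuous on an open set $\Omega\subset\R^n$, with $\sigma_p(\Hess\phi)\ge\theta$ in the support sense. Then there is $\psi\in C^\infty(\Omega)$ with
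\[
|\psi-\phi|\le1,\qquad\sigma_p(\Hess\psi)\ge\theta/2 .
\]
\end{lemma}

\textbf{Proof.}
Choose a locally finite family of open balls $B_j$ such that the concentric balls $\frac12B_j$ cover $\Omega$, the closure of $2B_j$ lies in $\Omega$, and $\theta_j:=\inf_{2B_j}\theta\ge\frac34\sup_{2B_j}\theta$. On the intersection of $2B_j$ with any affine $p$-plane, the function $\phi-\theta_j|x|^2/(2p)$ is subharmonic in the support sense, and hence subharmonic \cite{ca}. So for each fixed $p$-plane $E$ we have $\tr_E\Hess\phi\ge\theta_j$ on $2B_j$ as a distribution. It follows that all sufficiently fine mollifications of $\phi$ satisfy $\sigma_p(\Hess)\ge\frac34\theta$ on $B_j$.

Let $\zeta_j$ be smooth, with $|\zeta_j|\le1$, equal to $1$ on $\frac12B_j$ and to $-1$ near $\partial B_j$. Choose $0<\epsilon_j\le1/2$ with $p\epsilon_j\|\Hess\zeta_j\|\le\theta_j/4$. Let $\phi_j$ be the sum of $\epsilon_j\zeta_j$ and a mollification as above which differs from $\phi$ by less than $\epsilon_j/4$ on $\overline{B_j}$. Then $\sigma_p(\Hess\phi_j)\ge\theta/2$ on $B_j$, and
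\[
\phi_j-\epsilon_j/4>\phi\ \text{ on }\tfrac12B_j,\qquad
\phi_j+\epsilon_j/4<\phi\ \text{ near }\partial B_j .
\]
Let $\xi_j$ be independent random variables with smooth densities supported in $[-\epsilon_j/4,\epsilon_j/4]$, and define the regularized maximum
\[
\psi(x)=\mathbb E\,\max_{j:\,x\in B_j}\big(\phi_j(x)+\xi_j\big).
\]
Near $\partial B_j$ the $j$th term never attains the maximum. Therefore $\psi$ is locally a smooth function of finitely many $\phi_j$. This function is convex, and its partial derivatives $a_j$ are nonnegative with sum $1$. Hence $\Hess\psi\ge\sum a_j\Hess\phi_j$, and the concavity of $\sigma_p$ gives the desired bound. Finally, $\phi\le\psi\le\phi+3/4$.
\qed

\textbf{Proof of Theorem \ref{thm1}.}
Let $c\in X_{-r}$, and put $d=d(c)$ and $\delta=d-r$, so that $0<\delta\le d$. With $\ell$ as in Lemma \ref{lem1}, the function $\phi_c=-\log(\ell-r)$ touches $\phi$ from below at $c$, and
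\[
\Hess\phi_c(c)=\frac A\delta+\frac{\nu\otimes\nu}{\delta^2}.
\]
Let $E$ be an $(n-k)$-plane. Since $k-1=hr$, Lemma \ref{lem2} gives
\[
\tr_EA\ge h-\frac{hr+s^2}{d}=\frac{h\delta-s^2}d .
\]
Consequently
\[
\tr_E\Hess\phi_c(c)\ge\frac hd+s^2\Big(\frac1{\delta^2}-\frac1{\delta d}\Big)\ge\frac hd,
\]
which is \eqref{main}.

Let $\psi$ be given by Lemma \ref{lem3}. It is bounded below by Corollary \ref{cor2}, and it tends to $+\infty$ at the boundary of $X_{-r}$. Thus $\psi+|x|^2$ has compact sublevel sets in $X_{-r}$, and $\sigma_{n-k}$ of its Hessian is positive. A sufficiently close Morse approximation has the same two properties, so all its critical points have index at most $n-k-1$. The last assertion follows from \cite[Theorem 3.5]{mi}.
\qed

\section{Controlled Deformations}\label{s4}

This section does not involve mean curvature. We show that a set which can be grown in boundedly many local steps, each satisfying a $p$-convexity condition, has a deformation of bounded size to dimension $p-1$.

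Fix $L>0$. For $z\in\Z^n$ consider the cubes
\[
Q_z=L\big(z+(-1,1)^n\big),\qquad Q_z'=L\big(z+[-\tfrac34,\tfrac34]^n\big).
\]
The \emph{color} of $z$ is its class modulo $2$. We number the colors $1,\dots,N$, where $N=2^n$. Cubes $Q_z$ of the same color are disjoint.

\begin{proposition}\label{prop1}
Let $\Omega\subset\R^n$ be open, let $1\le p\le n$, and let $F_0,\dots,F_N\in C^\infty(\Omega)$. Put $D_i=\{F_i\le0\}$. Assume the following.
\begin{enumerate}
\item[(i)] $D_0$ is empty, each $D_i$ is closed in $\R^n$, and $0$ is a regular value of each $F_i$.
\item[(ii)] $F_{i-1}-F_i$ is nonnegative and vanishes outside the cubes $Q'_z$ of color $i$.
\item[(iii)] If $f=(1-t)F_{i-1}+tF_i$ with $0\le t\le1$, then $\sigma_p(\Hess f)>0$ at every point where $f=0$ and $\nabla f=0$.
\end{enumerate}
Then $D_N$ is $C_nL$-deformable in $\Omega$ to dimension $p-1$.
\end{proposition}

We first examine what happens in a single cube.

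\begin{lemma}\label{lem4}
Under these assumptions, let $Q=Q_z$ have color $i$. Then $D_i\cap Q$ is homotopy equivalent, relative to $D_{i-1}\cap Q$, to a space obtained from $D_{i-1}\cap Q$ by attaching finitely many cells of dimension at most $p-1$.
\end{lemma}

\textbf{Proof.}
We work in $\Omega\cap Q$. Write
\[
F=F_{i-1},\qquad G=F_{i-1}-F_i\ge0,\qquad f_t=F-tG .
\]
The sets $M_t=\{f_t\le0\}$ increase from $D_{i-1}\cap Q$ to $D_i\cap Q$ as $t$ goes from $0$ to $1$. They change only within the compact set $D_i\cap Q_z'$.

Suppose that $f_t(x)=0$ and $\nabla f_t(x)=0$. If $G(x)$ were zero, then $\nabla G(x)$ would vanish too, since $G\ge0$. We would get $F(x)=0$ and $\nabla F(x)=0$, contrary to (i). Hence $G(x)>0$, and (i) also shows that $0<t<1$. Put $\tau=F/G$ on $\{G>0\}$. The points $x$ in question are exactly the critical points of $\tau$ with value $t\in[0,1]$. They form a compact subset of the open set $U=\{G>0,\ 0<\tau<1\}$. At each of them
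\[
\Hess\tau=G^{-1}\Hess f_t ,
\]
so $\sigma_p(\Hess\tau)>0$ there by (iii).

Make a $C^2$-small change of $\tau$, with compact support in $U$, so that it becomes a Morse function on $U$ with distinct critical values, and change $F=G\tau$ accordingly. This does not affect $M_0$ or $M_1$. By compactness we still have $\sigma_p(\Hess\tau)>0$ at the critical points. There are now finitely many of them, and each has index at most $p-1$.

On an interval of $t$ containing no critical value of $\tau$, the hypersurfaces $\{f_t=0\}$ are regular. They are carried to one another by the flow of the time-dependent field $G\nabla f_t/|\nabla f_t|^2$, cut off away from $\{f_t=0\}$. This field has compact support. So on such an interval the inclusions among the $M_t$ are homotopy equivalences. When $t$ crosses a critical value, the same flow applies away from the critical point. Near that point $M_t=\{\tau\le t\}$, and the Morse lemma shows that one cell is attached, of dimension equal to the index \cite[\S3]{mi}. The inclusions of $M_0$ are cofibrations, so the resulting homotopy equivalence is one relative to $M_0$ \cite[Proposition 0.19]{ha}.
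\qed

\textbf{Proof of Proposition \ref{prop1}.}
Fix a locally finite triangulation $T$ of $\Omega$ whose simplices have diameter at most $L$. Let $T'$ be its $(p-1)$-skeleton, and put $\rho_i=i(2\sqrt n+1)L$. We construct, by induction on $i$, a homotopy $R^i_t:D_i\to\Omega$ from the inclusion to a map into $T'$ which moves points by at most $\rho_i$. For $i=0$ there is nothing to do.

Suppose that $R^{i-1}$ is given. Let $Q=Q_z$ have color $i$, and put $Z=D_{i-1}\cap Q$. Let $P$ be the subcomplex of $T$ generated by the simplices at distance at most $\rho_{i-1}$ from $Q$, and let $P'=P\cap T'$. Then $P$ contains $\Omega\cap Q$ and all the sets $R_t^{i-1}(Z)$, and $P'$ contains $R_1^{i-1}(Z)$. By cellular approximation the pair $(P,P')$ is $(p-1)$-connected \cite[Corollary 4.12]{ha}.

Let $Y\supset Z$ be the space given by Lemma \ref{lem4}. We have maps $\alpha:D_i\cap Q\to Y$ and $\alpha':Y\to D_i\cap Q$, both equal to the identity on $Z$, such that $\alpha'\alpha$ is homotopic to the identity relative to $Z$. We extend $R^{i-1}|_Z$, one cell at a time, to a homotopy $S_t:Y\to P$ with $S_0=\alpha'$ and $S_1(Y)\subset P'$. For a cell $B^q$, the map is already defined on
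\[
(B^q\times\{0\})\cup(\partial B^q\times[0,1]).
\]
This is a $q$-disc whose boundary $\partial B^q\times\{1\}$ is sent into $P'$. Since $q\le p-1$, this disc can be deformed into $P'$ relative to its boundary, and that deformation supplies the extension to $B^q\times[0,1]$.

Now define $R^i$ on $D_i\cap Q$ as follows. For $0\le t\le1/2$ use the homotopy from the identity to $\alpha'\alpha$. For $1/2\le t\le1$ use $S_{2t-1}\circ\alpha$. On $Z$ this is the homotopy which rests until time $1/2$ and then runs through $R^{i-1}$ at double speed. We use this last description as the definition of $R^i$ on all of $D_{i-1}$.

The set $D_{i-1}$ and the sets $D_i\cap Q'_z$ of color $i$ form a locally finite closed cover of $D_i$, and the definitions agree on overlaps. Hence $R^i$ is continuous, and it ends in $T'$. A point of $D_i\cap Q$ stays in $P$, so it moves by at most $2\sqrt nL+\rho_{i-1}+L=\rho_i$. This completes the induction.
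\qed

\section{Upper Bound Estimate of the Width}\label{s5}

We now build the slowly varying factor. Fix a smooth function $\beta:\R^n\to[0,1]$ which equals $1$ on $[-\frac12,\frac12]^n$ and is supported in $[-\frac34,\frac34]^n$. Put $\beta_z(x)=\beta(x/L-z)$. Then $\sum_z\beta_z^2\ge1$, and at most $N$ of the $\beta_z$ are nonzero at any point. For a combination
\[
w=\sum_zt_z\beta_z^2,\qquad0\le t_z\le\Lambda,
\]
differentiation and the Cauchy--Schwarz inequality give
\begin{equation}\label{slow}
\|\Hess w\|\le\frac{C_n\Lambda}{L^2},\qquad|\nabla w|^2\le\frac{C_n\Lambda}{L^2}\,w .
\end{equation}

\textbf{Proof of Theorem \ref{thm2}.}
Let $p=n-k$ and $\Omega=X_{-1}$. We apply Theorem \ref{thm1} with $h=k-1$ and $r=1$. By Corollary \ref{cor2} we have $d\le n-1$ and $h/d\ge1/(n-1)$. So Lemma \ref{lem3} gives $\psi\in C^\infty(\Omega)$ with
\begin{equation}\label{psi}
|\psi+\log(d-1)|\le1,\qquad\sigma_p(\Hess\psi)\ge\frac1{2n}.
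\end{equation}
Put $\Lambda=3+\log(n/\epsilon)$. Let $g_i$ be $\Lambda$ times the sum of $\beta_z^2$ over all $z$ of color at most $i$, so that $g_0=0$ and $g_N\ge\Lambda$. Define
\[
F_i=\psi+a-g_i,\qquad i=0,\dots,N .
\]
By Sard's theorem we can choose $a\in(1+\log n,\,2+\log n)$ so that $0$ is a regular value of every $F_i$.

We check the hypotheses of Proposition \ref{prop1}. Since $\psi>-1-\log n$, we have $F_0>0$. On $D_i$ the function $\psi$ is bounded above, so $d-1$ is bounded away from zero, and $D_i$ is closed in $\R^n$. Thus (i) holds, and (ii) is clear. A convex combination $f$ of $F_{i-1}$ and $F_i$ has the form $\psi+a-w$ with $w$ as in \eqref{slow}. Therefore
\[
\sigma_p(\Hess f)\ge\frac1{2n}-\frac{pC_n\Lambda}{L^2}.
\]
This is positive when $L$ is $\sqrt\Lambda$ times a suitable constant depending only on $n$. Thus (iii) holds.

On $X_{-(1+\epsilon)}$ we have, by \eqref{psi},
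\[
\psi+a\le\log(1/\epsilon)+3+\log n=\Lambda\le g_N .
\]
So $X_{-(1+\epsilon)}\subset D_N$. Since $\Lambda\le C_n\log(2/\epsilon)$, the theorem follows from Proposition \ref{prop1}.
\qed

For $k=1$ we can go all the way to the boundary. The reason is that the right side of \eqref{main} is then large where $d-r$ is small.

\textbf{Proof of Theorem \ref{thm3}.}
Let $p=n-1$ and let $\Omega$ be the interior of $X$. Choose a smooth vector field on $\R^n$, of length at most $1$, which points strictly inward along $\partial X$. Its flow up to time $1$ deforms $X$ within itself, moving points by at most $1$, onto a set $X'\subset\Omega$ which is closed in $\R^n$. It suffices to deform $X'$.

Theorem \ref{thm1} with $h=k=1$ and $r=0$, together with Lemma \ref{lem3}, gives $\psi\in C^\infty(\Omega)$ with $|\psi+\log d|\le1$ and $\sigma_p(\Hess\psi)\ge1/(2d)$. Put $u=e^{-\psi}$. Then
\begin{equation}\label{u}
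\frac de\le u\le e\,d<3n,\qquad\sigma_p(\Hess\psi)\ge\frac1{2eu}.
\end{equation}
Let $L$ be a constant depending only on $n$, to be fixed below. Each set $X'\cap Q'_z$ is a compact subset of $\Omega$. So we may choose $0<\epsilon_z\le1$ such that $2N\epsilon_z\le u$ on it. Define
\[
w_i=\sum_{\operatorname{color}(z)\le i}\epsilon_z\beta_z^2\;+\;3n\!\!\sum_{\operatorname{color}(z)>i}\!\!\beta_z^2,\qquad F_i=a\,w_i-u .
\]
Here $a\in(1,2)$ is chosen to be a regular value of all the functions $u/w_i$, so that $0$ is a regular value of each $F_i$.

We have $F_0>0$, because $w_0\ge3n$. Each $w_i$ is positive and continuous on $\R^n$, while $u\to0$ at $\partial X$; hence $D_i$ is closed in $\R^n$. So (i) and (ii) hold. By the choice of the $\epsilon_z$ we have $aw_N\le u$ on $X'$, that is, $X'\subset D_N$.

It remains to check (iii). A convex combination of $F_{i-1}$ and $F_i$ has the form $f=w-u$, where $w>0$ satisfies \eqref{slow} with $\Lambda=6n$. In particular $\|\Hess\log w\|\le C_n/(L^2w)$. At a point where $w=u$ and $\nabla w=\nabla u$,
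\[
\Hess f=u\,(\Hess\log w-\Hess\log u)=u\,(\Hess\log w+\Hess\psi).
\]
By \eqref{u}, at such a point
\[
\sigma_p(\Hess f)\ge\frac1{2e}-\frac{pC_n}{L^2}.
\]
The constant here does not depend on the $\epsilon_z$. We fix $L$, depending only on $n$, so that the right side is positive. Proposition \ref{prop1} now completes the proof.
\qed

\textbf{Proof of Corollary \ref{cor1}.}
For $k=1$, apply Theorem \ref{thm3} to $\epsilon X$. For $k\ge2$, dilate $X$ by the factor $1+\epsilon/(k-1)$. The dilated domain has $H\ge k-1$, and the set $\{d\ge1\}$ is sent into $\{d>1+\epsilon/n\}$. Apply Theorem \ref{thm2} with $\epsilon/n$ in place of $\epsilon$.
\qed

\section{Upper Bound Estimate of the Length of Tunnels}\label{s6}

\textbf{Proof of Theorem \ref{thm4}.}
Put $m=n-2$ and $\delta=d-1$. By Corollary \ref{cor2}, $0<\delta\le1/m$ on $X_{-1}$.

We begin with convexity. By Theorem \ref{thm1} with $k=n-1$, the function $-\log\delta$ is convex on every segment contained in $X_{-1}$. On such a segment $\delta$ is therefore at least the smaller of its values at the endpoints. Fix $x_0\in X_{-1}$. The set of $x$ with $[x_0,x]\subset X_{-1}$ is open, and the bound just obtained shows that it is closed in $X_{-1}$. Hence it is the whole component of $x_0$.

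Next let $t\mapsto c(t)$, $t\in J$, be a maximal open line segment in $X_{-1}$, with unit direction $v$, and regard $\delta$ as a function of $t$. We must show that $|J|\le\pi/\sqrt m$. Use the notation of Section \ref{s2} at a point $c=c(t)$. On $\nu^\perp$ the form $A$ has $m+1$ eigenvalues. Each is at most $1/d$, and their sum is at least $m$. So each is at least $m-m/d=m\delta/d$. In \eqref{upper} replace $v$ by $sv$ and take $w=s\mu v^T$, where $\mu$ is any real number. Expanding in $s$ gives
\begin{equation}\label{taylor}
\delta(t+s)\le\delta(t)+s\langle v,\nu\rangle+\frac{s^2}{2}\,|v^T|^2\,\frac{(1-\mu)^2-\mu^2m\delta}{1+\delta}+o(s^2).
\end{equation}
The choice $\mu=1$ shows that $\delta$ is concave on $J$. At almost every $t$ it is twice differentiable, and there $\delta'=\langle v,\nu\rangle$, $|v^T|^2=1-\delta'^2$, and
\[
\delta''\le-(1-\delta'^2)\,\frac{m\delta}{1+\delta}.
\]
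This inequality rules out an interval on which $\delta$ is constant. It also rules out a half-line in $J$, since along one a bounded positive concave function would have a positive limit and a derivative tending to zero. So $J=(t_-,t_+)$ is bounded, $\delta$ tends to zero at both ends, and $\delta$ attains its maximum $a\le1/m$ at a single point $t_0$.

For $t\ne t_0$ we have $m\delta<1$, and we may take $\mu=1/(1-m\delta)$ in \eqref{taylor}. Since $(1-m\delta)(1+\delta)\le1-m\delta^2$, we obtain
\begin{equation}\label{ode}
(1-m\delta^2)\,\delta''+m\delta\,(1-\delta'^2)\le0\qquad\text{almost everywhere}.
\end{equation}
On $(t_0,t_+)$ we have $\delta'<0$. Consider there the function
\[
\mathcal E=(1-\delta'^2)(1-m\delta^2),
\]
which has bounded variation. The absolutely continuous part of its derivative is $-2\delta'$ times the left side of \eqref{ode}, and so is nonpositive. The singular part is nonpositive as well, because $\delta'^2$ is nondecreasing. Hence $\mathcal E\le1-ma^2$, which gives
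\[
\delta'^2\ge\frac{m(a^2-\delta^2)}{1-m\delta^2}\ge m(a^2-\delta^2).
\]
It follows that
\[
t_+-t_0\le\int_0^a\frac{d\delta}{\sqrt{m(a^2-\delta^2)}}=\frac\pi{2\sqrt m}.
\]
The same bound holds for $t_0-t_-$, and the diameter estimate is proved.

Finally we show that the constant is optimal. The rotationally symmetric domain $\{(x',z)\in\R^{n-1}\times\R\mid|x'|\le\rho(z)\}$ has $H=m$ when
\[
\frac{m}{\rho\sqrt{1+\rho'^2}}-\frac{\rho''}{(1+\rho'^2)^{3/2}}=m .
\]
For small $\eta>0$, the solution with $\rho(0)=1+\eta$ and $\rho'(0)=0$ is periodic; it describes a Delaunay unduloid. Linearization at $\rho=1$ gives $\rho(z)=1+\eta\cos(\sqrt m\,z)+O(\eta^2)$ on bounded intervals. Since $\rho'=O(\eta)$, we have $d(0,z)=\rho(z)+O(\eta^2)$. So $X_{-1}$ contains a segment of the axis whose length tends to $\pi/\sqrt m$ as $\eta\to0$.
\qed

We close with two questions that our argument leaves open. The first concerns the threshold itself. Theorems \ref{thm3} and \ref{thm4} show that no margin $\epsilon$ is needed when $k=1$ or $k=n-1$. For the other values of $k$, the bound in Theorem \ref{thm2} grows, though slowly, as $\epsilon\to0$. The second asks whether the mean curvature threshold can be replaced by the spectral threshold of \cite{ll}.

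\textbf{Questions.} \emph{Let $2\le k\le n-2$. If $H\ge k-1$, is $\width_{n-k-1}(X_{-1})$ bounded in terms of $n$ alone? Is this width finite if, instead, the bottom of the Dirichlet spectrum of $X$ exceeds that of the $k$-dimensional unit ball?}

\end{document}
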